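\documentclass[12pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fG}{\mathfrak{G}}
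\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bfS}{\mathbf{S}}
\newcommand{\dGr}{\mathbf{Gr}}
\newcommand{\Sbar}{\overline{\Sigma}}
\newcommand{\Stil}{\widetilde{\Sigma}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\coker}{coker}

\title[Orbit closures of tame quivers]{Normalized orbit closures of tame quivers have rational singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in characteristic zero, the normalization of the orbit closure of any representation of a Euclidean quiver has rational singularities. The same holds for the closure of the set of matrix polynomials with a given complete eigenstructure. We resolve these varieties by towers of Grassmannians over Quot schemes of weighted projective lines, and we prove a vanishing theorem for tautological bundles on the strata of these Quot schemes.
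\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The representations of a quiver $Q$ with dimension vector $d$ form a vector space $\Rep_d$. Their isomorphism classes are the orbits of $\GL_d=\prod_i \GL(d_i)$. Among the closures of these orbits are the generic determinantal varieties and the closures of conjugacy classes of nilpotent matrices, which have rational singularities. In this paper we show what remains of that property for an arbitrary tame quiver.

We work over an algebraically closed field $k$ of characteristic $0$. An arrow $a$ goes from the vertex $sa$ to the vertex $ta$, and the Euler form of $Q$ is
\[
  \langle d,e\rangle=\sum_i d_ie_i-\sum_a d_{sa}e_{ta}.
\]

\begin{definition}
A connected quiver is tame if $\langle d,d\rangle\geq 0$ for all $d$, or equivalently if it is Dynkin or Euclidean (extended Dynkin).
\end{definition}

For example, the Kronecker quiver is tame, and its representations are the matrix pencils. Its orbit closures can already be quite singular: Zwara \cite{Zwa03} found one that is neither normal nor Cohen--Macaulay. Chindris \cite{Chi07} carried this example over to every non-Dynkin quiver without oriented cycles. This leaves the question of whether the defect disappears after normalization. Our main theorem answers it for tame quivers.

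\begin{theorem}\label{thm:main}
Let $M$ be any finite-dimensional representation of a tame quiver. Then the normalization of the closure of the orbit of $M$ has rational singularities. In particular, it is Cohen--Macaulay.
\end{theorem}

We deduce Theorem \ref{thm:main} from a statement about maps of vector bundles. Let $X$ be a weighted projective line, viewed as an orbifold curve, whose canonical bundle $\omega$ has negative degree. Certain tilting bundles $T=\bigoplus_i T_i$ on $X$, called slices, have as endomorphism algebra the path algebra of a Euclidean quiver (see Section \ref{subsec:slices}). A \emph{slice bundle} is a direct sum of copies of the summands $T_i$ of one slice. On $\bP^1$, the slice bundles are the balanced bundles. Given vector bundles $\cA,\cB,\cK$ and a coherent sheaf $\cC$, set
\[
  \Sigma=\Sigma_{\cA,\cB}(\cK,\cC)=\{\varphi\in\Hom(\cA,\cB) : \ker\varphi\cong\cK,\ \coker\varphi\cong\cC\}.
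\]

\begin{theorem}\label{thm:maps}
Let $\cA$ and $\cB$ be slice bundles, and suppose that $\Sigma$ is nonempty. Then its closure $\Sbar$ is irreducible, and the normalization of $\Sbar$ has rational singularities.
\end{theorem}

Orbit closures correspond to the case where $\cA$ and $\cB$ come from the same slice. Allowing different slices gives, for instance, the following.

\begin{corollary}
In the space of $b\times a$ matrix polynomials of degree at most $\ell$, consider those having the same minimal indices and the same finite and infinite elementary divisors as a given one. The normalization of the closure of this set has rational singularities.
\end{corollary}
\begin{proof}
Such a matrix is a map $\cO(-\ell)^{\oplus a}\to\cO^{\oplus b}$ on $\bP^1$. The right minimal indices encode its kernel. The left minimal indices and the elementary divisors encode the locally free part and the torsion of its cokernel.
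\end{proof}

Our resolution of $\Sbar$ starts from a Quot scheme, which records the image of $\varphi$. A tower of Grassmannians over it then imposes the isomorphism class of the kernel. This reduces Theorem \ref{thm:maps} to a vanishing statement that involves only the cokernel. Transposing $\varphi$ and repeating the reduction, we reach the case where only the torsion of the cokernel is constrained. A Koszul complex and Bott's theorem control the choice of one subrepresentation, but a constraint on the torsion requires a whole flag. We therefore move the flag into the base of a family of representations and choose a single subrepresentation in that family. The resulting space is singular and has unwanted points, and a weight computation shows that they do not affect its cohomology.

Orbit closures in Dynkin types $A$ and $D$ are normal with rational singularities, by \cite{ADK81}, \cite{BZ01} and \cite{BZ02}. The same is true for oriented cycles, by Lusztig's comparison with affine Schubert varieties \cite{Lus90}. We refer to \cite{Zwa11} for a survey. The closest predecessor of Theorem \ref{thm:main} known to us is due to L\H{o}rincz and Weyman \cite{LW19}, who build on work of Sutar \cite{Sut15}. They prove it for $1$-step representations, whose orbit closures are resolved by the choice of a single subrepresentation, and they also prove normality for $1$-step representations of Dynkin quivers. The $1$-step hypothesis is restrictive. For the Kronecker quiver it forces the orbit to be stable under linear changes of the two arrows, so it excludes every pencil that has an eigenvalue. As far as we know, Theorem \ref{thm:main} is new already for the Kronecker quiver. We do not address which orbit closures are normal.

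On $\bP^1$, Str{\o}mme \cite{Str87} described Quot schemes as zero loci in products of two Grassmannians. Marian, Oprea and Sam \cite{MOS22}, Lin \cite{Lin25}, and Gautam, Lin and Sinha \cite{GLS25} applied Bott's theorem to the resulting Koszul complex to study tautological bundles. Lin deduced from such a vanishing theorem that certain splitting loci have rational singularities. We use the same technique in Proposition \ref{prop:tits}. The theorems in these papers concern the whole Quot scheme, while we need vanishing on each of its strata.

To state it, let $\cB$ be a slice bundle and let $\cC$ be a quotient sheaf of $\cB$. Let $Z(\cB,\cC)$ be the closure, in the Quot scheme of $\cB$, of the set of subsheaves $\cV$ with $\cB/\cV\cong\cC$. Given any slice $T=\bigoplus_iT_i$ and $n\gg0$, the spaces $\Hom(T_i\otimes\omega^n,\cV)$ are the fibers of vector bundles $V_i$ on $Z(\cB,\cC)$. We write $\bfS_\lambda$ for Schur functors.

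\begin{theorem}\label{thm:vanishing}
Let $\widetilde{Z}$ be a resolution of singularities of $Z(\cB,\cC)$, and let $n$ be sufficiently large. Then for all partitions $\lambda^i$,
\[
  H^{>0}\Big(\widetilde{Z},\ \bigotimes_i\bfS_{\lambda^i}V_i^\vee\Big)=0.
\]
\end{theorem}

\section{Tame quivers and sheaves on weighted projective lines}\label{sec:prelim}

This section collects the background that we need, and shows that Theorem \ref{thm:maps} implies Theorem \ref{thm:main}. All stacks below are quotients of schemes of finite type by linear algebraic groups, or derived zero loci in such quotients.

\subsection{Slices}\label{subsec:slices}
The following facts are standard; see \cite{GL87}, \cite{Hap88} and \cite{Len07}.

\begin{enumerate}
\item[(S1)] The category of coherent sheaves on $X$ is hereditary and Krull--Schmidt. Every sheaf is the direct sum of a vector bundle and a torsion sheaf, and $\Ext^1$ from a vector bundle to a torsion sheaf vanishes. The torsion sheaves supported at a point with stabilizer of order $p$ are the nilpotent representations of the oriented cycle with $p$ vertices.

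\item[(S2)] The Auslander--Reiten quiver of vector bundles on $X$ is $\Z\Delta$ for a Euclidean quiver $\Delta$, with translation $-\otimes\omega$. A \emph{slice} is the direct sum $T=\bigoplus_iT_i$ of the bundles on a section of $\Z\Delta$. Duals and twists of slices are slices. The functor $R\Hom(T,-)$ is an equivalence from $D^b(X)$ to the derived category of a Euclidean quiver without oriented cycles, and every such quiver occurs for some $X$ and $T$. It sends the $T_i$ to the indecomposable projectives. It identifies the sheaves $\cF$ satisfying $\Ext^1(T,\cF)=0$ with the representations that have no preinjective summand.

\item[(S3)] Every indecomposable vector bundle is $F=T_i\otimes\omega^m$ for a unique pair $(i,m)$. We call $m$ the \emph{level} of $F$. If $m\leq0$, then $\Ext^1(T,F)=0$ and $\Hom(T,F)\neq0$. If $m>0$, then $\Hom(T,F)=0$.

\item[(S4)] One can pass from $T\otimes\omega$ to $T$ through a sequence of slices, at each step replacing one summand $F$ by $F'=F\otimes\omega^{-1}$. In the almost split sequence $0\to F\to E\to F'\to0$, the summands of $E$ belong to both the old and the new slice. They index the arrows into the sink $F$ of the old quiver, and the arrows out of the source $F'$ of the new one. If $m_F(\cF)$ is the multiplicity of $F$ as a summand of a sheaf $\cF$, there is an exact sequence
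\begin{equation}\label{eq:AR}
  0\to\Hom(F',\cF)\to\Hom(E,\cF)\to\Hom(F,\cF)\to k^{m_F(\cF)}\to0.
\end{equation}
\end{enumerate}

An object is \emph{rigid} if it has no self-extensions; slice bundles are rigid. In a hereditary category, every bounded complex is isomorphic to the sum of its shifted cohomology objects. Hence
\begin{equation}\label{eq:cone}
  \varphi\in\Sigma_{\cA,\cB}(\cK,\cC)\quad\Longleftrightarrow\quad\Cone(\varphi)\cong\cC\oplus\cK[1].
\end{equation}

We will use one known case of Theorem \ref{thm:main}. It combines \cite[Section 11]{Lus90} with the rationality of the singularities of affine Schubert varieties \cite[Theorem 8.2.2]{Kum02}.

\begin{theorem}[\cite{Lus90}, \cite{Kum02}]\label{thm:cyclic}
The orbit closure of a nilpotent representation of an oriented cycle is normal and has rational singularities.
\end{theorem}

\subsection{Quiver Grassmannians}
Let $\fM_d=[\Rep_d/\GL_d]$. Let $\fM_{d,e}$ be the stack of pairs of representations $V\subset W$ such that $V$ and $W/V$ have dimension vectors $d$ and $e$. The map $\fM_{d,e}\to\fM_d\times\fM_e$ is a vector bundle stack, so $\fM_{d,e}$ is smooth, and
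\begin{equation}\label{eq:dim}
  \dim\fM_d=-\langle d,d\rangle,\qquad\dim\fM_{d,e}=-\langle d+e,d+e\rangle+\langle d,e\rangle.
\end{equation}
The fiber of $\fM_{d,e}\to\fM_{d+e}$ over $W$ is the quiver Grassmannian $\Gr_d(W)$.

\begin{lemma}\label{lem:rigid}
Let $W$ be rigid. Then $\Gr_d(W)\to\fM_d\times\fM_e$ is smooth. If $\fT$ is a smooth irreducible stack over $\fM_e$, then $\Gr_d(W)\times_{\fM_e}\fT$ is smooth over $\fM_d$, and it is irreducible or empty.
\end{lemma}
\begin{proof}
The orbit of $W$ is open, so $[\Gr_d(W)/\Aut W]$ is open in $\fM_{d,e}$. Its base change to $\fT$ is therefore open in a vector bundle stack over $\fM_d\times\fT$. The lemma follows because $\Aut W$ is smooth and connected.
\end{proof}

The next lemma is the analogue for $X$ of Str{\o}mme's description of Quot schemes.

\begin{lemma}\label{lem:far}
Fix a slice $T$, a class $w\in K_0(X)$, and a bounded family of sheaves $\cW$. Let $T'=T\otimes\omega^n$ with $n\gg0$. Then $\Ext^1(T',-)$ vanishes on each $\cW$ and on each subsheaf $\cV\subset\cW$ of class $w$. Moreover, $\cV\mapsto\Hom(T',\cV)$ is a bijection from these subsheaves to the subrepresentations of $\Hom(T',\cW)$ with dimension vector $(\chi(T_i',w))_i$.
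\end{lemma}
\begin{proof}
The degrees of all subsheaves of the $\cW$ are bounded above. Since $\cV$ has fixed rank and degree, the degrees of its locally free summands are also bounded below. As $\deg\omega<0$, their levels are bounded, and (S3) gives the first claim. The map is then injective by (S2).

A subrepresentation $V$ of $\Hom(T',\cW)$ has no preinjective summand, since a preinjective representation has no nonzero map to $\Hom(T',\cW)$. If $V$ has the given dimension vector, its inclusion therefore comes from a map $f:\cV\to\cW$, where $\cV$ has class $w$ and $\Hom(T',\ker f)=0$. Thus $\ker f$ is a sum of bundles of level greater than $n$. If it were nonzero, then for large $n$ the image of $f$ would violate the degree bound.
\end{proof}

Accordingly, we regard $Z(\cB,\cC)$ as a subvariety of a quiver Grassmannian of $\Hom(T',\cB)$, and the $V_i$ as its tautological subbundles.

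\begin{definition}
Let $V=(V_i)$ be a family of representations. A vector bundle on the base is \emph{positive} if it is a direct sum of bundles $\bigotimes_i\bfS_{\lambda^i}V_i^\vee$, where the $\lambda^i$ are partitions.
\end{definition}

Tensor products of positive bundles are positive. Given vector spaces $A_i$, the sheaf of functions on the total space of $\bigoplus_i\Hom(A_i,V_i)$ is, by Cauchy's formula,
\begin{equation}\label{eq:cauchy}
  \bigotimes_i\Sym(A_i\otimes V_i^\vee)=\bigoplus_{(\lambda^i)}\ \bigotimes_i\bfS_{\lambda^i}A_i\otimes\bfS_{\lambda^i}V_i^\vee.
\end{equation}
So the structure sheaf of this total space has no higher cohomology if no positive bundle does. The converse holds when $\dim A_i\geq\operatorname{rk}V_i$ for all $i$.

\subsection{Bott's theorem}
Let $0\to V\to W\to C\to0$ be the tautological sequence on a Grassmann bundle, with $V$ and $C$ of ranks $d$ and $e$. Given nonincreasing sequences $\alpha\in\Z^d$ and $\beta\in\Z^e$, put
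\[
  x_p=\alpha_p-p,\qquad y_q=q-1-\beta_q.
\]
We use Bott's theorem \cite[Corollary 4.1.9]{Wey03} in the following form. If $x_p=y_q$ for some $p,q$, then all direct images of $\bfS_\alpha V\otimes\bfS_\beta C^\vee$ vanish. Otherwise exactly one is nonzero. It sits in degree
\[
  \delta=\#\{(p,q):x_p>y_q\},
\]
and it is the bundle associated with $W$ and an irreducible representation of $\GL(d+e)$. For a partition $\lambda$ with at most $d$ parts, the bundle $\bfS_\lambda V^\vee$ has direct image $\bfS_\lambda W^\vee$, in degree $0$.

\begin{lemma}[compare \cite{Sut15}, \cite{LW19}]\label{lem:hook}
Suppose that $x_p\neq y_q$ for all $p,q$. Then there is an integer $0\leq u\leq\min(d,e)$ such that $\delta\leq\sum_{p\leq u}(\alpha_p+\beta_p)-u^2$.
\end{lemma}
\begin{proof}
The $x_p$ strictly decrease and the $y_q$ strictly increase, so the pairs with $x_p>y_q$ form a Young diagram. Let $u$ be the length of its diagonal. Each box of the hook at $(p,p)$, other than the corner, corresponds to a term of one of the two sequences lying strictly between $y_p$ and $x_p$. These terms are distinct integers. So the hook has at most $x_p-y_p=\alpha_p+\beta_p-(2p-1)$ boxes. Now sum over $p\leq u$.
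\end{proof}

\subsection{Orbit closures as loci of maps}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:maps}]
A Dynkin quiver is a subquiver of a Euclidean quiver without oriented cycles, and we may extend $M$ by zero. If $Q$ is an oriented cycle, split one vertex into a source and a sink, and add an arrow from the former to the latter. The representations of $Q$ form the open substack where the new arrow is invertible. So we may assume that $Q$ is the quiver of a slice $T$.

Let $d$ be the dimension vector of $M$. There are projective representations $P_0,P_1$ such that every representation of dimension vector $d$ is the cokernel of an injection $P_1\to P_0$. A subrepresentation of $P_0$ is projective, hence determined up to isomorphism by its dimension vector. The space $I$ of injections $P_1\to P_0$ is therefore an $\Aut(P_1)$-torsor over a quiver Grassmannian of $P_0$. By Lemma \ref{lem:rigid}, the map $\coker:I\to\fM_d$ is smooth, and it is surjective.

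Under (S2), $P_1$ and $P_0$ correspond to slice bundles $\cA$ and $\cB$. Let $\cK$ and $\cC$ be the kernel and cokernel of the map $\cA\to\cB$ given by a presentation of $M$. By \eqref{eq:cone}, the preimage in $I$ of the orbit of $M$ is $\Sigma_{\cA,\cB}(\cK,\cC)$, so the preimage of its closure is $\Sbar\cap I$. Normalization commutes with smooth base change, and rational singularities descend along smooth surjections.
\end{proof}

\section{A resolution of singularities of \texorpdfstring{$\Sbar$}{the locus of maps}}\label{sec:resolution}

We resolve $\Sbar$ by recording the images of the maps $\Hom(F,\cA)\to\Hom(F,\cB)$ for finitely many indecomposable bundles $F$. Resolutions by Grassmannians of subfunctors appear in \cite{Zwa02} and \cite{CFR13}. What matters here is the order in which the images are chosen.

Let $\cA,\cB,\cK,\cC$ be as in Theorem \ref{thm:maps}, and write $\cA=\bigoplus_iA_i\otimes T_i$ for a slice $T$. Levels will be taken with respect to $T$. Choose any $n\geq0$ such that $T'=T\otimes\omega^n$ satisfies
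\begin{equation}\label{eq:far}
  \Ext^1(T',\cB\oplus\cK)=0.
\end{equation}
Then $\Ext^1(T',\cA\oplus\cC)=0$ as well. For a vector bundle $F$, set
\[
  v(F)=\dim\Hom(F,\cA)-\dim\Hom(F,\cK).
\]
This is the rank of $\Hom(F,\varphi)$ for every $\varphi\in\Sigma$. Let $B=\Hom(T',\cB)$, a rigid representation. By \eqref{eq:cone} and (S2), a map $\varphi$ lies in $\Sigma$ if and only if the induced map $\varphi_*:\Hom(T',\cA)\to B$ satisfies
\begin{equation}\label{eq:modules}
  \ker\varphi_*\cong\Hom(T',\cK),\qquad\coker\varphi_*\cong\Hom(T',\cC).
\end{equation}

Let $d=(v(T_i'))_i$, and let $Z^\circ\subset\Gr_d(B)$ be the set of $V$ with $B/V\cong\Hom(T',\cC)$. For large $n$, its closure is $Z(\cB,\cC)$. Choose an equivariant projective resolution of the orbit closure of $\Hom(T',\cC)$ that is an isomorphism over the orbit, and let $Z_0$ be its pullback to $\Gr_d(B)$. By Lemma \ref{lem:rigid}, $Z_0$ is an irreducible projective variety, smooth over $\fM_d$. It contains $Z^\circ$ as a dense open subset.

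By (S4), there are slices $T'=T^{(0)},T^{(1)},\dots,T^{(r)}=T$, each obtained from the previous one by replacing a summand $F$ of positive level with $F'=F\otimes\omega^{-1}$. Such an $F$ is not a summand of $\cA$. Applying \eqref{eq:AR} to $\cA$ and to $\cK$ gives
\begin{equation}\label{eq:room}
  v(E)-v(F')=v(F)+m_F(\cK)\geq v(F).
\end{equation}

\begin{definition}
We define projective schemes $Z_j$, each carrying a family of subrepresentations $V\subset\Hom(T^{(j)},\cB)$. The component $V(F)$ of this family at a summand $F$ will have rank $v(F)$, and we extend the notation additively in $F$. Given $Z_j$, let $0\to F\to E\to F'\to0$ be the sequence that leads from $T^{(j)}$ to $T^{(j+1)}$. Let $V(F')$ be the tautological subbundle on the Grassmann bundle $\Gr(v(F'),V(E))$ over $Z_j$, and let $Z_{j+1}$ be the zero scheme of the composite
\[
  V(F')\to V(E)\to V(F).
\]
By \eqref{eq:AR}, on $Z_{j+1}$ we have $V(F')\subset\Hom(F',\cB)$, which gives the new family. Finally, let $\Stil$ be the total space of $\bigoplus_i\Hom(A_i,V(T_i))$ over $Z_r$, and let
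\[
  \rho:\Stil\to\bigoplus_i\Hom(A_i,\Hom(T_i,\cB))=\Hom(\cA,\cB)
\]
be the natural projective morphism.
\end{definition}

\begin{example}
Let $X=\bP^1$ and $\cA=A\otimes\cO$. The almost split sequences are the twists of the Euler sequence. A point of $Z_r$ lying over a subsheaf $\cV\subset\cB$ is a graded submodule of $\bigoplus_jH^0(\cV(j))$ that contains everything in high degrees and has the Hilbert function dictated by $\cK$. The tower chooses its graded pieces from the highest degree down. A point of $\Stil$ adds a map from $A$ to the piece of degree zero.
\end{example}

\begin{theorem}\label{thm:resolution}
The variety $\Stil$ is smooth and irreducible. The subset $\rho^{-1}(\Sigma)$ is open and maps bijectively onto $\Sigma$. In particular, $\Sbar$ is irreducible and $\rho:\Stil\to\Sbar$ is a resolution of singularities.
\end{theorem}

\subsection{Smoothness and irreducibility}
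Let $\fM^{(j)}$ be the stack of representations of the quiver of $T^{(j)}$ with dimension vector given by $v$.

\begin{lemma}\label{lem:smooth}
The map $Z_j\to\fM^{(j)}$ is smooth for every $j$. The section that defines $Z_{j+1}$ is regular.
\end{lemma}
\begin{proof}
We know the first claim for $j=0$, so assume it for some $j$. Let $\fY$ be the stack of pairs consisting of a point $V$ of $\fM^{(j)}$ and a subspace $V(F')\subset V(E)$ of dimension $v(F')$ that maps to zero in $V(F)$. For a fixed subspace, this is a system of independent linear conditions on the map $V(E)\to V(F)$. So $\fY$ is cut out by a regular section in the Grassmann bundle over $\fM^{(j)}$. The same holds for its smooth base change $Z_{j+1}=Z_j\times_{\fM^{(j)}}\fY$.

The map $\fY\to\fM^{(j+1)}$ lands in the open substack where $V(F')\to V(E)$ is injective. Over this substack, $\fY$ parametrizes a vector space $V(F)$ together with an arbitrary map $V(E)/V(F')\to V(F)$. Hence both maps in $Z_{j+1}\to\fY\to\fM^{(j+1)}$ are smooth.
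\end{proof}

The next lemma is an instance of Bott's theorem for Grassmannians of two-term complexes \cite{Jia22}. We give the short direct proof.

\begin{lemma}\label{lem:step}
Let $\pi:Z_{j+1}\to Z_j$ be the projection. Then $R\pi_*\cO=\cO$. If $\cP$ is a positive bundle on $Z_{j+1}$, then $R\pi_*\cP$ is represented by a bounded complex of positive bundles in degrees $\leq0$.
\end{lemma}
\begin{proof}
By the projection formula, we may take $\cP=\bfS_\lambda V(F')^\vee$. On the Grassmann bundle, $\cP$ has a Koszul resolution with terms
\[
  \bfS_\lambda V(F')^\vee\otimes\bigwedge\nolimits^{h}\big(V(F')\otimes V(F)^\vee\big)
  =\bigoplus_{|\mu|=h}\bfS_\lambda V(F')^\vee\otimes\bfS_\mu V(F')\otimes\bfS_{\mu'}V(F)^\vee,
\]
where $\mu'$ is the transpose of $\mu$. Only partitions with $\mu_1\leq v(F)$ contribute. So the terms are sums of bundles $\bfS_\alpha V(F')\otimes\bfS_{\mu'}V(F)^\vee$ with $\alpha_1\leq v(F)$. By \eqref{eq:room}, $v(F)$ is at most the rank $e$ of the tautological quotient.

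Apply Bott's theorem with $\beta=0$, so that the $y_q$ are $0,\dots,e-1$. If $\alpha_1\geq1$, then $x_1=\alpha_1-1$ is one of them, and all direct images vanish. Otherwise $\bfS_\alpha V(F')$ is a Schur functor of $V(F')^\vee$, and its only direct image is the same Schur functor of $V(E)^\vee$. This proves the second claim. When $\lambda$ is empty we have $\alpha=\mu$, so only the term $h=0$ survives.
\end{proof}

By Lemma \ref{lem:smooth} the $Z_j$ are smooth, and by Lemma \ref{lem:step} they are connected. Hence $\Stil$ is smooth and irreducible.

\subsection{Birationality}

\begin{proof}[Proof of Theorem \ref{thm:resolution}]
Take a point of $\Stil$ lying over $\varphi$. We claim that $\Hom(F,\varphi)$ takes values in $V(F)$ for every indecomposable $F$ of level between $0$ and $n$. In level $0$ this holds because the $A_i$ generate the representation $\Hom(T,\cA)$. For $F$ of positive level, the map $\Hom(E,\cA)\to\Hom(F,\cA)$ is surjective by \eqref{eq:AR}. So the claim follows by descending induction along the slices $T^{(j)}$.

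Let $\Omega\subset\Stil$ be the open set of points that lie over $Z^\circ$ and at which all the maps $\Hom(F,\cA)\to V(F)$ are surjective. Suppose that $\varphi\in\Sigma$. The images of the $\Hom(F,\varphi)$ have dimension $v(F)$, and they define a point of $\Omega$ over $\varphi$. By the claim, this is the only point of $\Stil$ over $\varphi$.

It remains to show that $\rho(\Omega)\subset\Sigma$, for which we check \eqref{eq:modules}. The condition on the cokernel holds by the definition of $Z^\circ$. For the kernel, note that
\[
  \dim\Hom(F,\ker\varphi)=\dim\Hom(F,\cK)
\]
for all $F$ of level at most $n$. In levels $0,\dots,n$ this is the surjectivity condition. In negative levels both sides vanish, since $\Hom(F,\cA)=0$ by (S3). By \eqref{eq:AR}, each bundle of level at most $n$ then has the same multiplicity in $\ker\varphi$ as in $\cK$. The functor $\Hom(T',-)$ kills the bundles of higher level, so $\ker\varphi_*=\Hom(T',\ker\varphi)\cong\Hom(T',\cK)$.
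\end{proof}

\section{Rational singularities}\label{sec:rational}

Since $\Sbar$ is affine, its normalization has rational singularities if and only if $H^{>0}(\Stil,\cO)=0$. Note also that the groups in Theorem \ref{thm:vanishing} do not depend on the choice of $\widetilde{Z}$. Indeed, any two resolutions are dominated by a third, and $Rg_*\cO=\cO$ for a proper birational map $g$ between smooth varieties.

\begin{proposition}\label{prop:reduction}
If Theorem \ref{thm:vanishing} holds for the pair $(\cB,\cC)$, then Theorem \ref{thm:maps} holds for $\Sigma_{\cA,\cB}(\cK,\cC)$ for all $\cA$ and $\cK$.
\end{proposition}
\begin{proof}
Carry out the construction of Section \ref{sec:resolution} with $n$ large. By hypothesis, positive bundles on $Z_0$ have no higher cohomology. By Lemma \ref{lem:step} and induction, the same is true on $Z_r$. Then \eqref{eq:cauchy} gives $H^{>0}(\Stil,\cO)=0$.
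\end{proof}

Everything will follow from one special case.

\begin{proposition}\label{prop:base}
Theorem \ref{thm:vanishing} holds when $\cC$ is the direct sum of a rigid vector bundle and a torsion sheaf.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:maps} and \ref{thm:vanishing} assuming Proposition \ref{prop:base}]
By Proposition \ref{prop:reduction}, it is enough to prove Theorem \ref{thm:vanishing}. Write $\cC=\cG\oplus\cR$ with $\cG$ locally free and $\cR$ torsion. Let $T'=T\otimes\omega^n$ with $n\gg0$, and let $V\subset\Hom(T',\cB)$ be a subrepresentation with quotient $\Hom(T',\cC)$. Put $A_i=V_i$ and $\cA=\bigoplus_iA_i\otimes T_i'$. The evaluation map $\Hom(T',\cA)\to V$ is surjective. Its kernel is projective, so it equals $\Hom(T',\cK)$ for a direct sum $\cK$ of copies of the $T_i'$. In particular $\cK$ is rigid, and $\Sigma=\Sigma_{\cA,\cB}(\cK,\cC)$ is nonempty.

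Transposition of maps identifies $\Sigma$ with
\[
  \Sigma_{\cB^\vee,\cA^\vee}\big(\cG^\vee,\ \cK^\vee\oplus\mathcal{E}xt^1(\cR,\cO)\big).
\]
Here $\cB^\vee$ and $\cA^\vee$ are slice bundles and $\cK^\vee$ is rigid. By Propositions \ref{prop:base} and \ref{prop:reduction}, the normalization of $\Sbar$ has rational singularities.

Now apply Theorem \ref{thm:resolution} to $\Sigma$ itself. The slice $T'$ containing the summands of $\cA$ already satisfies \eqref{eq:far}, so we may take a tower with no steps. Then $\Stil$ is the total space of $\bigoplus_i\Hom(A_i,V_i)$ over a resolution $Z_0$ of $Z(\cB,\cC)$. We have just shown that $H^{>0}(\Stil,\cO)=0$. By \eqref{eq:cauchy}, positive bundles on $Z_0$ have no higher cohomology.
\end{proof}

\subsection{Quiver Grassmannians in families}
Let $W$ be a family of representations of dimension vector $d+e$ over a smooth stack $\fT$. We write $\dGr_d(W)$ for the derived fiber product $\fT\times_{\fM_{d+e}}\fM_{d,e}$. It is the derived zero locus of a section of a vector bundle on a smooth stack in two ways:
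\begin{enumerate}
\item[(a)] in the product of the Grassmann bundles $\Gr(d_i,W_i)$ over $\fT$, for the vector bundle $\bigoplus_a\Hom(V_{sa},W_{ta}/V_{ta})$;
\item[(b)] in the space of tuples of injective linear maps $V_i\to W_i$ over $\fM_d\times\fT$, for the vector bundle $\bigoplus_a\Hom(V_{sa},W_{ta})$.
\end{enumerate}
Indeed, when $\fT=\fM_{d+e}$ both sections are transverse to zero and cut out $\fM_{d,e}$. In either description, cohomology on $\dGr_d(W)$ is the hypercohomology of the Koszul complex.

The following estimate is that of \cite{Sut15} and \cite{LW19}, with positive coefficients added. For the Kronecker quiver, compare \cite{Lin25} and \cite{GLS25}.

\begin{proposition}\label{prop:tits}
Let $Q$ be tame. Suppose that every vector bundle on $\fT$ associated with $(W_i)$ and a representation of $\GL_{d+e}$ has vanishing higher cohomology. Then $H^{>0}(\dGr_d(W),\cP)=0$ for every positive bundle $\cP$.
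\end{proposition}
\begin{proof}
We use description (a), and write $C_i=W_i/V_i$. The Koszul complex tensored with $\cP$ has in degree $-h$ the sum of the bundles
\[
  \cP\otimes\bigotimes_a\bfS_{\mu^a}V_{sa}\otimes\bfS_{(\mu^a)'}C_{ta}^\vee,\qquad\sum_a|\mu^a|=h.
\]
Let $\bigotimes_i\bfS_{\alpha^i}V_i\otimes\bfS_{\beta^i}C_i^\vee$ be an irreducible summand with a nonzero direct image on $\fT$, in degree $\delta$. By Bott's theorem and the hypothesis on $\fT$, it suffices to show that $\delta\leq h$.

Let $u=(u_i)$ be the vector given by Lemma \ref{lem:hook} at the various vertices. The weights of $\cP$, as a functor of the $V_i$, have nonpositive coordinates. Any $m$ coordinates of a weight of $\bfS_\mu$ sum to at most $\mu_1+\dots+\mu_m$. Therefore
\[
  \delta\leq\sum_i\sum_{p\leq u_i}(\alpha^i_p+\beta^i_p)-\sum_iu_i^2
  \leq\sum_a\Big(\sum_{p\leq u_{sa}}\mu^a_p+\sum_{q\leq u_{ta}}(\mu^a)'_q\Big)-\sum_iu_i^2.
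\]
The first $u_{sa}$ rows and the first $u_{ta}$ columns of $\mu^a$ share at most $u_{sa}u_{ta}$ boxes. Hence $\delta\leq h-\langle u,u\rangle\leq h$.
\end{proof}

We next study how $\dGr_d(W)$ changes when $W$ is enlarged by an extension. Let $W'$ be a family of representations over a smooth stack $\fT'$. Let $L=\bigoplus_SS\otimes U_S$, where $S$ runs over finitely many representations that have endomorphism ring $k$ and no nonzero maps to one another. Thus $G=\Aut L=\prod_S\GL(U_S)$. Let $\fT$ be the stack of extensions $0\to W'\to W\to L\to0$, with $L$ taken up to isomorphism. Explicitly, over $\fT'$,
\[
  \fT=[\bA/(N\rtimes G)],\qquad\bA=\bigoplus_a\Hom(L_{sa},W'_{ta}),\qquad N=\bigoplus_i\Hom(L_i,W_i').
\]
For a subrepresentation $V\subset W$, the composite $V\to L$ gives linear maps $U_S^\vee\to\Hom(V,S)$. Let $\dGr_d(W)^\flat$ be the open substack where all of them are injective.

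The proof of the next lemma is Teleman's weight argument \cite{Tel00}, applied to a Koszul complex as in \cite{HL20}.

\begin{lemma}\label{lem:weights}
Suppose that $\langle d,\underline{\dim}\,S\rangle\geq\dim U_S$ for all $S$. Then restriction identifies the derived direct images on $\fM_d\times\fT'$ of the structure sheaves of $\dGr_d(W)$ and $\dGr_d(W)^\flat$.
\end{lemma}
\begin{proof}
After a smooth base change, we may replace $\fM_d\times\fT'$ by a smooth affine variety $Y$ on which the $V_i$ and $W_i'$ are trivial. Let $I$ be the space of tuples of injections $V_i\to W_i'\oplus L_i$. In description (b), $\dGr_d(W)$ is given by a Koszul complex on $[Y\times\bA\times I/(N\rtimes G)]$, whose terms are the exterior powers of $\bigoplus_aV_{sa}\otimes W_{ta}^\vee$.

The components $V_i\to L_i$ of a point of $I$ amount to linear maps
\[
  f_S:\bigoplus_iV_i\otimes S_i^\vee\to U_S,
\]
which are invariant under $N$. Stratify $I$ by the vector $c=(c_S)$, where $c_S=\dim\coker f_S$. The open stratum $c=0$ gives $\dGr_d(W)^\flat$. It suffices to show that each Koszul term has no equivariant cohomology with supports in a stratum with $c\neq0$.

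Fix subspaces $U_S^0\subset U_S$ of codimension $c_S$, with stabilizer $P\subset G$. Let $I^0\subset I$ be the locus where each $f_S$ has image $U_S^0$. The stratum is smooth and equals $[Y\times\bA\times I^0/(N\rtimes P)]$. Its normal bundle is $\nu=\bigoplus_S\Hom(\ker f_S,U_S/U_S^0)$. The local cohomology of $\cO$ along the stratum has an exhaustive filtration with quotients $\det\nu\otimes\Sym^m\nu$. We must therefore show that the tensor product $\cF$ of such a quotient with a Koszul term has no cohomology on the stratum.

Let $\mathbb{G}_m$ act on each $U_S$ with weight $0$ on $U_S^0$ and weight $1$ on a complement. It acts trivially on $Y\times I^0$. Write $s=\underline{\dim}\,S$ and $u_S=\dim U_S$. The bundle $\nu$ has weight $1$ and rank $\sum_Sc_S(\sum_id_is_i-u_S+c_S)$. The Koszul terms have weights at least $-\sum_Sc_S\sum_ad_{sa}s_{ta}$. The functions on $\bA$ have nonnegative weights. So every weight of $H^*(Y\times\bA\times I^0,\cF)$ is at least
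\[
  \sum_Sc_S\big(\langle d,s\rangle-u_S+c_S\big)>0.
\]
The Lie algebra $\mathfrak{u}$ of the unipotent radical of $N\rtimes P$ is $N\oplus\bigoplus_S\Hom(U_S/U_S^0,U_S^0)$, so $\mathfrak{u}^\vee$ has nonnegative weights. The $\mathfrak{u}$-cohomology of $H^*(Y\times\bA\times I^0,\cF)$ thus has only positive weights. It has no invariants under the Levi subgroup containing our $\mathbb{G}_m$, and the equivariant cohomology of $\cF$ vanishes.
\end{proof}

Let $d'=d-\underline{\dim}\,L$, and let $\fE$ be the stack of extensions $0\to V'\to V\to L\to0$ with $V'\in\fM_{d'}$, again with $L$ taken up to isomorphism. It is smooth over $\fM_{d'}$, with irreducible fibers.

\begin{lemma}\label{lem:pushout}
The open substack of $\dGr_d(W)$ where $V\to L$ is surjective is isomorphic, over $\fM_d$, to $\dGr_{d'}(W')\times_{\fM_{d'}}\fE$.
\end{lemma}
\begin{proof}
Write $l=\underline{\dim}\,L$ and $e=\underline{\dim}\,W-d$. Consider the open substack of the derived fiber product $\fM_{d,e}\times_{\fM_{d+e}}\fM_{d'+e,l}$ where the two subrepresentations $V$ and $W'$ span $W$. There $W$ is the pushout of $V$ and $W'$ over $V'=V\cap W'$. So the underlying classical stack is $\fM_{d',e}\times_{\fM_{d'}}\fM_{d',l}$. This stack is smooth, and by \eqref{eq:dim} its dimension is
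\[
  -\langle d',d'\rangle-\langle e,e\rangle-\langle l,l\rangle-\langle e,d'\rangle-\langle l,d'\rangle
  =-\langle d+e,d+e\rangle+\langle d,e\rangle+\langle d'+e,l\rangle.
\]
The right side is the expected dimension, so the derived structure is trivial. The lemma follows by derived base change along $\fT'\times BG\to\fM_{d'+e}\times\fM_l$.
\end{proof}

Our last lemma lets us pass from a smooth stack to a resolution contained in it.

\begin{lemma}\label{lem:retract}
Let $\fY$ be a smooth irreducible stack with a morphism to an affine space $\bA^m$. Let $Y\subset\fY$ be a nonempty open substack that is a variety, proper over $\bA^m$. Then $H^i(Y,\cO)$ is a direct summand of $H^i(\fY,\cO)$ for every $i$.
\end{lemma}
\begin{proof}
The closure of the diagonal copy of $Y$ in $\fY\times_{\bA^m}Y$ is representable and proper over $\fY$, and it is an isomorphism over $Y$. Let $\fY'$ be an equivariant resolution of this closure that leaves $Y$ unchanged. Since $\fY$ is smooth, $H^i(\fY',\cO)=H^i(\fY,\cO)$. The inclusion $Y\subset\fY'$ is a section of the second projection $\fY'\to Y$, which gives the splitting.
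\end{proof}

\subsection{Proof of Proposition \ref{prop:base}}
Write $\cC=\cG\oplus\cR$, with $\cG$ a rigid vector bundle and $\cR$ torsion. Choose an effective divisor $D$ such that $\cR$ is an $\cO_D$-module.

\medskip\noindent\emph{Step 1: the complementary torsion sheaf.}
Let $\cV\subset\cB$ have quotient $\cC$, and let $\overline{\cV}$ be its saturation. Then $\cB/\overline{\cV}\cong\cG$ and $\overline{\cV}(-D)\subset\cV$. With $\cN=\cV/\overline{\cV}(-D)$ and $\cJ=\overline{\cV}|_D$, we have an exact sequence
\[
  0\to\cN\to\cJ\to\cR\to0.
\]
At each point of $D$, the $\cO_D$-modules are modules over some $k[t]/(t^m)$, graded by a finite cyclic group. Restrictions of vector bundles to $D$ are therefore both projective and injective. In particular $\cJ\oplus\cG|_D\cong\cB|_D$, so the isomorphism class of $\cJ$ does not depend on $\cV$. By Schanuel's lemma, its dual, and the Krull--Schmidt theorem, every subsheaf $\cN'\subset\cJ$ satisfies
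\begin{equation}\label{eq:schanuel}
  \cN'\cong\cN\quad\Longleftrightarrow\quad\cJ/\cN'\cong\cR.
\end{equation}
So the isomorphism class of $\cN$ does not depend on $\cV$ either.

Let $\cN=\cN_0\supset\cN_1\supset\dots\supset\cN_\ell=0$ be the radical filtration. Write its layers as $\cL_j=\cN_{j-1}/\cN_j=\bigoplus_\cS\cS\otimes U_{j,\cS}$, where $\cS$ runs over simple sheaves. Let $w_j\in K_0(X)$ be the class of the preimage of $\cN_j$ in $\cV$. The preimage of $\cN_{j-1}$ is a vector bundle that surjects onto $\cL_j$, so
\begin{equation}\label{eq:hyp}
  \chi(w_{j-1},\cS)\geq\dim U_{j,\cS}\qquad\text{for all $j$ and $\cS$}.
\end{equation}

\medskip\noindent\emph{Step 2: a family of ambient sheaves.}
For $0\leq j\leq\ell$, let $\fT_j$ be the smooth stack of iterated extensions
\[
  \cB(-D)=\cW_\ell\subset\cW_{\ell-1}\subset\dots\subset\cW_j,\qquad\cW_{i-1}/\cW_i\cong\cL_i.
\]
Thus $\fT_\ell$ is a point. The sheaves $\cW_i$ are allowed to have torsion.

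View $\cN$ as a nilpotent representation of a disjoint union of oriented cycles. Let $\overline{O}$ be its orbit closure and $\Gamma$ the group acting. Consider the variety of pairs consisting of a flag of graded subspaces, with the dimensions of the $\cN_j$, and a representation whose arrows send each step of the flag into the next. It is a vector bundle over a flag variety. The condition that the flag be the radical filtration is open. It forces the representation to be isomorphic to $\cN$, because a nilpotent representation of an oriented cycle is determined by the ranks of its paths. So this variety is a resolution of $\overline{O}$.

Let $\overline{\fT}$ be the vector bundle over $[\overline{O}/\Gamma]$ whose fiber at $\cN'$ is $\Ext^1(\cN',\cB(-D))$. It is the quotient of an affine variety by a reductive group, so quasi-coherent sheaves on it have no higher cohomology. The map $g:\fT_0\to\overline{\fT}$ that forgets the intermediate sheaves is a flat base change of the above resolution. By Theorem \ref{thm:cyclic}, $Rg_*\cO=\cO$. Hence vector bundles pulled back from $\overline{\fT}$ have no higher cohomology on $\fT_0$. Note that the family $\cW_0$ is pulled back from $\overline{\fT}$.

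Every point of $\overline{O}$ is an $\cO_D$-module. So the canonical map $\cW_0\to\cW_0(D)$ lands in $\cW_\ell(D)=\cB$. This gives a map of families
\begin{equation}\label{eq:toB}
  \cW_0\to\cB
\end{equation}
extending the inclusion $\cB(-D)\subset\cB$.

\medskip\noindent\emph{Step 3: vanishing on a smooth stack.}
Let $T'=T\otimes\omega^n$, with $n$ so large that Lemma \ref{lem:far} applies to $(\cB,w_0)$ and to each $(\cW_j,w_j)$. Let $d^j$ be the dimension vector corresponding to $w_j$, and let
\[
  \fG_j=\dGr_{d^j}(\Hom(T',\cW_j))\to\fT_j.
\]
By Step 2 and Proposition \ref{prop:tits}, positive bundles on $\fG_0$ have no higher cohomology.

Under $\Hom(T',-)$, the stack $\fT_{j-1}$ becomes the stack of extensions of $L_j=\Hom(T',\cL_j)$ by the family $\Hom(T',\cW_j)$ over $\fT_j$. The equivalence (S2) preserves Euler forms, so \eqref{eq:hyp} is the hypothesis of Lemma \ref{lem:weights} for $\fG_{j-1}$. We claim that $\fG_{j-1}^\flat$ is the locus where $V\to L_j$ is surjective. It clearly contains this locus. Conversely, a point of $\fG_{j-1}^\flat$ is $V=\Hom(T',\cV)$ for a subsheaf $\cV\subset\cW_{j-1}$. Since $\cL_j$ is semisimple, the condition defining $\fG_{j-1}^\flat$ says that $\cV\to\cL_j$ is surjective. The kernel is a subsheaf of $\cW_j$ of class $w_j$, on which $\Ext^1(T',-)$ vanishes. So $V\to L_j$ is surjective. By Lemma \ref{lem:pushout},
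\[
  \fG_{j-1}^\flat\cong\fG_j\times_{\fM_{d^j}}\fE_j,
\]
where $\fE_j$ is the stack of extensions of $L_j$ by points of $\fM_{d^j}$.

Define open substacks $\fY_j\subset\fG_j$ by $\fY_\ell=\fG_\ell$ and $\fY_{j-1}=\fY_j\times_{\fM_{d^j}}\fE_j$. Since $\cB(-D)$ is rigid, the map from the point $\fT_\ell$ to the stack of representations is smooth. So $\fG_\ell$ is an ordinary quiver Grassmannian, smooth and irreducible by Lemma \ref{lem:rigid}. It follows that every $\fY_j$ is smooth and irreducible.

We show by descending induction that the structure sheaves of $\fG_j$ and $\fY_j$ have the same derived direct image on $\fM_{d^j}$. Suppose that this holds for $j$. By flat base change, those of $\fG_{j-1}^\flat$ and $\fY_{j-1}$ have the same direct image on $\fE_j$, and hence on $\fM_{d^{j-1}}$. Lemma \ref{lem:weights} then lets us replace $\fG_{j-1}^\flat$ by $\fG_{j-1}$. Positive bundles are pulled back from $\fM_{d^0}$, so the projection formula gives
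\begin{equation}\label{eq:stackvanishing}
  H^{>0}(\fY_0,\cP)=H^{>0}(\fG_0,\cP)=0\qquad\text{for every positive $\cP$}.
\end{equation}

\medskip\noindent\emph{Step 4: a resolution of $Z(\cB,\cC)$ inside $\fY_0$.}
A point of $\fY_0$ is a subsheaf $\cV_\ell\subset\cB(-D)$ of class $w_\ell$, together with iterated extensions $\cV_\ell\subset\dots\subset\cV_0$ with quotients $\cV_{j-1}/\cV_j\cong\cL_j$. Let $\widetilde{Z}\subset\fY_0$ be the open substack where $\cV_0$ is locally free. An extension of $\cL_j$ by a vector bundle $\cV_j$ is given by linear maps $U_{j,\cS}\to\Ext^1(\cS,\cV_j)$, and it is locally free exactly when these are all injective. So $\widetilde{Z}$ is an iterated Grassmann bundle over $\fG_\ell$. In particular, it is a smooth irreducible projective variety.

The map \eqref{eq:toB} induces a map of families $V=\Hom(T',\cV_0)\to B=\Hom(T',\cB)$ over $\fY_0$. The kernel of $\cV_0\to\cB$ is torsion, so this map is injective over $\widetilde{Z}$. It defines a morphism $\widetilde{Z}\to\Gr_{d^0}(B)$.

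Consider the points of $\widetilde{Z}$ at which $\cB/\cV_\ell(D)\cong\cG$ and the $\cV_j/\cV_\ell$ form the radical filtration of $\cV_0/\cV_\ell$. They form an open set, because $\cG$ is rigid. At such a point, $\cV_\ell(D)$ is the saturation of $\cV_0$, its restriction to $D$ is isomorphic to $\cJ$, and $\cV_0/\cV_\ell\cong\cN$. By \eqref{eq:schanuel}, $\cB/\cV_0\cong\cG\oplus\cR$. The point is determined by $\cV_0$, and by Step 1 every subsheaf with quotient $\cC$ arises in this way. Therefore $\widetilde{Z}$ is a resolution of singularities of $Z(\cB,\cC)$.

\medskip\noindent\emph{Step 5: conclusion.}
Choose vector spaces $A_i$ of dimension $d^0_i$. Let $\fY$ be the total space of $\bigoplus_i\Hom(A_i,V_i)$ over $\fY_0$, and let $Y$ be its restriction to $\widetilde{Z}$. By \eqref{eq:cauchy} and \eqref{eq:stackvanishing}, $H^{>0}(\fY,\cO)=0$. The map $V\to B$ gives a morphism from $\fY$ to the affine space $\bigoplus_i\Hom(A_i,B_i)$. The variety $Y$ is proper over this space, since it is closed in its product with $\widetilde{Z}$. Lemma \ref{lem:retract} now gives $H^{>0}(Y,\cO)=0$. By \eqref{eq:cauchy}, positive bundles on $\widetilde{Z}$ have no higher cohomology. This proves Proposition \ref{prop:base}, and with it Theorems \ref{thm:main}, \ref{thm:maps} and \ref{thm:vanishing}. \qed

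\end{document}
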